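\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\g}{\mathfrak g}
\newcommand{\dd}{\mathfrak d}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\title{Words as rough path recursions\\ and the rate in Pansu's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Pansu proved that two word metrics on a nilpotent group with the same limit shape are asymptotic, and that rescaled word balls converge to the unit ball of a Carnot group. Gromov asked for the rate. We determine the optimal exponent in both statements. Asymptotic word metrics differ by $O(n^{1-1/\ell})$ at distance $n$, where $\ell$ is the \emph{derived length}, and this exponent cannot be lowered for any $\ell$. Earlier bounds had the nilpotency class $s$ in place of $\ell\le 1+\log_2s$. For Gromov--Hausdorff convergence, we show that $n^{-1/s}$ is the exact worst case rate in every class, whereas lattices in Carnot groups converge at rate $O(n^{-1/\ell})$. For these lattices we obtain the same improvement in the error term for volume growth. The method is a pathwise backward error analysis, resembling one in the theory of rough path recursions and iterated along the derived series.
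\end{abstract}

\section{Introduction}

The subject of this article is the large scale behaviour of a deterministic recursion. Let $\Gamma$ be a nontrivial, finitely generated, torsion-free nilpotent group, of class $s$ and derived length $\ell$. Given a finite symmetric generating set $S$, consider
\begin{equation}\label{rec}
g_{i+1}=g_i\,\xi_i,\qquad \xi_i\in S,
\end{equation}
started at the identity. The word length $d_S(g)$ is the least number of steps needed to reach $g$, and $S^n$ denotes the ball of radius $n$.

The group $\Gamma$ is a lattice in a simply connected nilpotent Lie group $G$. We identify $G$ with its Lie algebra $\g$ through the exponential map. Write $\g=\g^1\supset\g^2\supset\cdots$ for the lower central series and choose complements $\g^j=V_j\oplus\g^{j+1}$. Let $\pi$ be the projection onto $V_1$ and let $\delta_t$ act on $V_j$ as multiplication by $t^j$. Keeping only the $V_{i+j}$ component of $[V_i,V_j]$ defines a second group $G_\infty=(\g,*)$, of which the $\delta_t$ are automorphisms. We say that $\Gamma$ is of \emph{Carnot type} if the $V_j$ can be chosen so that $G=G_\infty$, and in that case we always choose them so.

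The \emph{shape} of $d_S$ is the convex hull $\Omega$ of $\pi S$. The natural continuous limit of \eqref{rec} is the left-invariant equation
\begin{equation}\label{ode}
\dot x(t)=x(t)\,u(t),\qquad u(t)\in\Omega .
\end{equation}
The least time in which \eqref{ode} joins two points defines a metric $d_0$ on $G$ and a metric $d_\infty$ on $G_\infty$. Pansu \cite{Pansu} proved that the ratios of $d_S(g)$, $d_0(g)$ and $d_\infty(g)$ tend to one as $g\to\infty$. He also proved that $\mathcal B_n=(S^n,d_S/n)$ converges, in the Gromov--Hausdorff sense, to the closed unit ball $\mathcal B_\infty$ of $(G_\infty,d_\infty)$. See \cite{Breuillard} for a full account. Gromov \cite{Gromov} asked how fast the convergence is. A few examples show what is known.

\begin{example}[Abelian groups]
On $\Z^q$, two word metrics with the same shape differ by a bounded amount. Burago \cite{Burago} proved this for periodic length metrics as well. The question of whether asymptotic metrics are at bounded distance on other groups is known as the Burago--Margulis problem; see \cite{AM,BLD}.
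\end{example}

\begin{example}[A twisted generator]\label{twist}
Let $\Gamma$ be the product of $\Z=\langle t\rangle$ with the Heisenberg group $\langle a,b\rangle$. Replacing the generator $t$ by $t[a,b]$ does not alter the shape, but it alters the length of $t^n$ by about $\sqrt n$ \cite{Breuillard,BLD}. In the language of rough paths, the two recursions have the same increments and their areas differ by a drift. Breuillard and Le Donne \cite{BLD} used this group to show that $n^{-1/2}$ is the optimal Gromov--Hausdorff rate in class two.
\end{example}

\begin{example}[Real powers of generators]\label{stoll}
Allowing $u(t)$ to range over the convex hull of $S$ in $\g$ gives the Stoll metric. In class two it is at bounded distance from $d_S$ \cite{Stoll}. Bodart \cite{Bodart} showed that this fails in class three, disproving a conjecture of \cite{BLD}.
\end{example}

\begin{example}[Groups of large class]
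For $s\ge3$, Breuillard and Le Donne obtained the rate $n^{-2/(3s)}$ for word metrics, and $n^{-1/s}$ for the ratio of two sub-Finsler metrics. Gianella \cite{Gianella} raised the exponent for word metrics to $1/s$; see also \cite[Theorem 2.6]{Bodart}. To our knowledge nothing better has been proved, even for unitriangular matrix groups, and no convergence slower than $n^{-1/2}$ has been exhibited for word metrics on nilpotent groups.
\end{example}

We shall see that there are two separate sources of error. The discrepancy between two metrics on the same group is governed by $\ell$. The passage from $G$ to $G_\infty$ is governed by $s$. We find the optimal exponent for each.

\subsection{Comparing metrics using backward error analysis}

Kelly \cite[Theorem 2.2 and Section 6]{Kelly} studies a recursion whose noise has no particular structure by replacing it, pathwise, with a differential equation. The increments of the noise are matched on a mesh, together with their iterated sums, by Carnot--Carath\'eodory geodesics. The local defects that remain are transported along the flow and added up.

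Our argument is also pathwise, because almost nothing is known about the letters of a geodesic word. Suppose that $g=u_0\cdots u_{K-1}$ and put $g_i=u_0\cdots u_{i-1}$. If each increment $u_i$ is replaced by $y_iu_i$, the new endpoint $h$ satisfies
\begin{equation}\label{transport}
hg^{-1}=\prod_{i=0}^{K-1}\Ad_{g_i}y_i .
\end{equation}
Cancelling this error at the end of the path is expensive, since conjugation has moved it into the deepest layers of $\g$. That is the origin of the exponent $1/s$. We cancel it along the path, in two steps.
\begin{enumerate}
\item Match the increments modulo a term of the derived series. Modulo the next term, \eqref{transport} is then a \emph{sum}.
\item Concentrate this sum on boundedly many mesh points by Carath\'eodory's theorem, and insert a geodesic at each of them to cancel it.
\end{enumerate}
The result serves as an increment on a mesh $K$ times coarser. Each round costs a fraction $O(1/K)$ of the length, and after $\ell$ rounds the endpoint is exact. So we can take $K^\ell\approx n$.

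Subdivision of geodesics is already used in \cite{Pansu,BLD}. The second step resembles the recombination of cubature measures in \cite{LL}. For the lower bounds we use central products like those studied for their Dehn functions in \cite{LPT}. We also use coordinates that can only increase along a drift. These are a classical obstruction to controllability \cite{Sussmann}, and a similar obstruction underlies Bodart's example.

Section \ref{results} states the theorems and Section \ref{apps} draws some consequences. Section \ref{background} collects standard facts. Sections \ref{words} and \ref{defects} carry out the first round and the later rounds of the scheme. The upper bounds are deduced in Section \ref{upper} and the lower bounds are proved in Section \ref{lower}.

\section{The main results}\label{results}

For a left-invariant metric $d$, we write $d(g)$ for the distance from $g$ to the identity. Constants denoted by $C$, or implicit in $\lesssim$ and $O(\cdot)$, may depend on the group, on the metrics and on the constants implicit in the hypotheses.

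\begin{defn}
A metric on $\Gamma$ is \emph{standard} if it is a word metric or the restriction of a left-invariant sub-Finsler metric on $G$. The latter is defined as in \eqref{ode}, with $u(t)$ in a compact convex symmetric set $U$ that generates $\g$. Its shape is $\pi U$.

A left-invariant metric $d$ on $\Gamma$ is \emph{periodic} if its balls are finite and any two points are the ends of a sequence $\gamma_0,\dots,\gamma_N$ with $\big|d(\gamma_i,\gamma_j)-|i-j|\big|\le C$. Its shape is the unit ball of the norm in Lemma \ref{burago} below.
\end{defn}

Standard metrics are periodic, and for them the two notions of shape agree. Asymptotic metrics have the same shape.

\begin{thm}\label{compare}
Let $d_1,d_2$ be periodic metrics on $\Gamma$ with the same shape.
\begin{enumerate}
\item[(i)] If both are standard, then $|d_1(g)-d_2(g)|\lesssim (1+d_1(g))^{1-1/\ell}$ for all $g\in\Gamma$.
\item[(ii)] In general, the same holds with $\ell+1$ in place of $\ell$.
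\item[(iii)] For every $\ell\ge3$ and $\eps>0$ there are a group of Carnot type and derived length $\ell$, generating sets $S,S'$ with the same shape, and elements $g_n$ such that, for all large $n$,
\[
d_{S'}(g_n)=n\qquad\text{and}\qquad d_S(g_n)\ge d_\infty(g_n)\ge n+n^{1-1/\ell-\eps}.
\]
\end{enumerate}
\end{thm}

Together with Example \ref{twist}, this shows that the exponent in (i) is optimal for every $\ell$.

\begin{thm}\label{GH}
\begin{enumerate}
\item[(i)] For every $(\Gamma,S)$ we have $d_{GH}(\mathcal B_n,\mathcal B_\infty)\lesssim n^{-1/s}$. If $\Gamma$ is of Carnot type, then $d_{GH}(\mathcal B_n,\mathcal B_\infty)\lesssim n^{-1/\ell}$.
\item[(ii)] For every $s\ge3$ there is a pair $(\Gamma,S)$, of class $s$ and derived length two, with $d_{GH}(\mathcal B_n,\mathcal B_\infty)\gtrsim n^{-1/s}$ for all large $n$.
\end{enumerate}
\end{thm}

Thus the optimal Gromov--Hausdorff exponent in class $s$ is exactly $1/s$. The first bound in (i) has Gianella's exponent and is reproved only for completeness.

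\begin{rmk}
For groups of Carnot type with $\ell\ge3$, we prove that $1/\ell$ is optimal for the convergence of $d_S/d_\infty$. We do not prove that it is optimal for their Gromov--Hausdorff convergence.
\end{rmk}

The upper bounds rest on an approximation theorem. Let $\dd_0=\g$ and $\dd_{k+1}=[\dd_k,\dd_k]$, viewed both as ideals and as normal subgroups, so that $\dd_\ell=0$. Fix a Euclidean norm on $\g$. For $R\ge1$ and $x=\sum x_j$ with $x_j\in V_j$, put
\[
|x|_R=\sum_{j=1}^sR^{-j}|x_j| .
\]

\begin{thm}\label{approx}
Let $d_1,d_2$ be periodic metrics with the same shape. Put $\sigma=0$ if both are standard and $\sigma=1$ otherwise. Let $1\le k\le\ell$, let $K\ge2$ be an integer and set $m=K^{k+\sigma}$. For every $g\in\Gamma$ with $d_1(g)\lesssim m$ there is $h\in\Gamma$ such that
\[
gh^{-1}\in\dd_k,\qquad |gh^{-1}|_m\lesssim 1/K,\qquad d_2(h)\le d_1(g)+Cm/K .
\]
The constants do not depend on $K$ or $g$.
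\end{thm}

\section{Some applications}\label{apps}

\subsection{Volume of balls}

Let $Q=\sum_jj\dim V_j$. The known relative error in $|S^n|\sim c_Sn^Q$ is $O(n^{-1})$ for $s\le2$ and $O(n^{-1/s})$ for $s\ge3$ \cite{Stoll,Gianella}.

\begin{cor}\label{volume}
If $\Gamma$ is of Carnot type, then $|S^n|=c_Sn^Q+O(n^{Q-1/\ell})$ for every $S$. In particular, $|S^{n}\setminus S^{n-1}|\lesssim n^{Q-1/\ell}$.
\end{cor}

\begin{proof}
Let $F$ be a bounded fundamental domain for $\Gamma\backslash G$, and normalise Haar measure so that $F$ has volume one. By Theorem \ref{compare}(i), the set $S^nF$ lies between the $d_\infty$-balls of radii $n\pm Cn^{1-1/\ell}$. The $d_\infty$-ball of radius $r$ has volume $c_Sr^Q$.
\end{proof}

Since $\dd_k\subset\g^{2^k}$, we have $\ell\le1+\log_2s$. For the unitriangular $N\times N$ integer matrices, the exponent improves from $1/(N-1)$ to $1/\lceil\log_2N\rceil$ when $N\ge4$. The corollary also covers free nilpotent groups. For metabelian groups of Carnot type the exponent is $1/2$, whatever the class. The conjecture of \cite{BLD} that the error is always $O(n^{Q-1})$ is not settled here.

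\subsection{The Stoll metric}

The metric of Example \ref{stoll} is standard and has the same shape as $d_S$. The two therefore differ by $O(n^{1-1/\ell})$ on $S^n$, whether or not $\Gamma$ is of Carnot type. In every metabelian nilpotent group the difference is $O(\sqrt n)$.

\subsection{Covers and finite extensions}

Suppose that $\Gamma$ is the deck group of a Riemannian cover of a closed manifold, or a subgroup of finite index in a group with a word metric. The metric induced on an orbit is periodic. If $\Gamma$ is of Carnot type, then Theorem \ref{compare}(ii) and the proof of Corollary \ref{volume} show that balls of radius $n$ in the ambient space have volume $cn^Q+O(n^{Q-1/(\ell+1)})$.

\section{A little nilpotent geometry}\label{background}

\subsection{Norms and lattices}

We have $|[x,y]|_R\lesssim|x|_R|y|_R$, uniformly in $R\ge1$. The Campbell--Hausdorff formula then gives the following bounds in $G$ and in $G_\infty$, uniformly in $R$ and $p$:
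\begin{align}
|\Ad_gx|_R&\lesssim|x|_R &&\text{if } |g|_R\lesssim1,\label{ad}\\
|gh^{-1}|_R+|g^{-1}h|_R&\lesssim|g-h|_R &&\text{if } |g|_R+|h|_R\lesssim1,\label{diff}\\
|y_1\cdots y_p|_R&\lesssim\textstyle\sum_i|y_i|_R &&\text{if } \textstyle\sum_i|y_i|_R\lesssim1.\label{prod}
\end{align}
Periodic metrics are quasi-isometric to word metrics. For them, and for sub-Finsler metrics on $G$ or $G_\infty$, Guivarc'h's ball-box estimate \cite{Guivarch,Breuillard} states that, for $R\ge1$,
\begin{equation}\label{box}
d(g)\lesssim R\quad\Longleftrightarrow\quad|g|_R\lesssim1 .
\end{equation}

We also need some facts about lattices \cite[Chapter 5]{CG}. There is an additive lattice $\Lambda$ of $\g$ with $\Lambda\subset\Gamma\subset\mathbb Q\Lambda$, and $\mathbb Q\Lambda$ is a Lie algebra over $\mathbb Q$. The ideals $\dd_k\cap\g^j$ are rational, so $\Lambda$ meets each of them in a lattice. Moreover, $\Gamma\cap\dd_k$ is cocompact in the group $\dd_k$.

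\subsection{Periodic metrics}

If $d$ is periodic, then for every $K$ each $g\in\Gamma$ has a factorisation
\begin{equation}\label{split}
g=u_0\cdots u_{K-1},\qquad u_i\in\Gamma,\qquad d(u_i)\le d(g)/K+C .
\end{equation}
The next lemma is Burago's theorem \cite{Burago}, and we recall his argument.

\begin{lemma}\label{burago}
Let $d$ be periodic and put $\bar d(v)=\min\{d(g):\pi g=v\}$ for $v\in\pi\Gamma$. There is a norm on $V_1$ with $\|v\|\le\bar d(v)\le\|v\|+C$.
\end{lemma}

\begin{proof}
The function $\bar d$ is symmetric, subadditive and comparable to $|v|$. Hence $\|v\|=\lim\bar d(nv)/n$ extends to a norm, and $\|v\|\le\bar d(v)$.

Join the identity to a shortest lift of $2v$ by a sequence as in the definition of a periodic metric. Project it to $V_1$ and interpolate linearly. By the Hobby--Rice theorem \cite{HR}, this curve can be cut at no more than $\dim V_1$ points so that the arcs fall into two families, each of total displacement $v$. Moving the cuts to the nearest vertices gives $2\bar d(v)\le\bar d(2v)+C$. Iteration yields $\bar d(v)\le2^{-j}\bar d(2^jv)+C$.
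\end{proof}

\section{Words as recursions}\label{words}

The \emph{development} of a bounded measurable control $u:[0,n]\to\g$ is the solution of $\dot x=xu$. The recursion \eqref{rec} agrees at integer times with the development of the control equal to $\xi_i$ on $[i,i+1)$. We can therefore compare words and paths by an estimate for differential equations.

\begin{lemma}\label{stability}
Let $R\ge1$ and $n\lesssim R$. Suppose that the controls $u,v$ satisfy $|u|+|v|\lesssim1$ and $\sup_t|\int_0^t\pi(u-v)|\lesssim1$. Let $x,y$ be their developments, each taken in either $G$ or $G_\infty$, from a common point with $|x(0)|_R\lesssim1$. Then $|x(t)-y(t)|_R\lesssim1/R$ on $[0,n]$.
\end{lemma}

\begin{proof}
By \eqref{box}, $|x|_R$ and $|y|_R$ stay bounded. In exponential coordinates, $\dot x=u+\frac12[x,u]+\cdots$ is a linear combination of the terms $\ad_x^ru$. A bracket of $x_{i_1},\dots,x_{i_r}$ and $u_i$ has size $O(R^{i_1+\dots+i_r})$, and it contributes to $V_j$ only if $i_1+\dots+i_r+i\le j$. Hence $\dot x_1=\pi u$ and
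\[
\dot x_j=P_j(x)\,\pi u+O(R^{j-2}),\qquad j\ge2 .
\]
Here $P_j$ is a matrix of polynomials in $x_1,\dots,x_{j-1}$, of weighted degree $j-1$, and it is the same for $G$ and $G_\infty$.

We show by induction that $|x_j-y_j|\lesssim R^{j-1}$. For $j=1$ this is the hypothesis. For $j\ge2$,
\[
x_j-y_j=\int\big(P_j(x)-P_j(y)\big)\pi u\,dt+\int P_j(y)\,d(x_1-y_1)+O(R^{j-1}).
\]
The first integrand is $O(R^{j-2})$ by induction. Integrate the second term by parts, using $|P_j(y)|\lesssim R^{j-1}$ and $|\frac d{dt}P_j(y)|\lesssim R^{j-2}$. Both integrals are $O(R^{j-1})$.
\end{proof}

\begin{lemma}\label{first}
Theorem \ref{approx} holds for $k=1$.
\end{lemma}

\begin{proof}
Suppose first that both metrics are standard, so that $m=K$. Let $n=\lceil d_1(g)\rceil$. Then $g$ is the endpoint of a bounded control $u$ on $[0,n]$ with $\pi u\in\Omega$, the common shape. Put $\omega_i=\int_i^{i+1}\pi u\in\Omega$.

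If $d_2$ is sub-Finsler, let $v$ be equal on $[i,i+1)$ to a point of its unit ball $U$ that projects to $\omega_i$. If $d_2=d_S$, write $\omega_i=\sum_{\xi\in S}\theta_{i,\xi}\,\pi\xi$ as a convex combination and put $N_\xi(i)=\lfloor\sum_{j<i}\theta_{j,\xi}\rfloor$. During $[i,i+1)$, let $v$ run through those letters $\xi$ for which $N_\xi(i+1)>N_\xi(i)$. This uses at most $|S|$ letters in each unit of time and at most $n$ letters in all.

In both cases Lemma \ref{stability} applies. By \eqref{diff}, the endpoint $h'$ of $v$ satisfies $d_2(h')\le n$ and $|gh'^{-1}|_K\lesssim1/K$. In particular, $\pi g-\pi h'$ is bounded. Multiplying $h'$ on the right by a bounded element, we obtain $h\in\Gamma$ with $\pi h=\pi g$. By \eqref{ad} and \eqref{prod}, it has the required properties.

For general periodic metrics we have $m=K^2$. Factor $g$ as in \eqref{split} for $d_1$. By Lemma \ref{burago}, there are $h_i\in\Gamma$ with $\pi h_i=\pi u_i$ and $d_2(h_i)\le d_1(u_i)+C$. The element $y_i=h_iu_i^{-1}$ has $|y_i|_K\lesssim1$ and no $V_1$ component, so $|y_i|_m\lesssim K^{-2}$. Take $h=h_0\cdots h_{K-1}$. Then $d_2(h)\le d_1(g)+CK$, and \eqref{transport}, \eqref{ad} and \eqref{prod} give $|gh^{-1}|_m\lesssim1/K$.
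\end{proof}

\section{Properties of the transported defects}\label{defects}

Multiplication in $\dd_k$ agrees with addition modulo $\dd_{k+1}$. The following lemma uses this to move all the defects to boundedly many mesh points. The corrections must belong to $\Gamma$, and rounding errors are amplified by conjugation. We treat the rounding errors as new defects, lying one step deeper in the lower central series.

\begin{lemma}\label{concentrate}
Let $1\le k<\ell$ and $K\le m$. Let $u_0,\dots,u_{K-1}\in\Gamma$ satisfy $|u_i|_m\lesssim1$ and put $g_i=u_0\cdots u_{i-1}$. Suppose that $z_0,\dots,z_{K-1}\in\Gamma\cap\dd_k$ satisfy $\sum_i|z_i|_m\lesssim1$. Then there are $c_i\in\Gamma\cap\dd_k$, only $O(1)$ of them nontrivial, such that $|c_i|_m\lesssim1$ and
\[
\sum_i\Ad_{g_i}c_i\equiv\sum_i\Ad_{g_i}z_i\pmod{\dd_{k+1}} .
\]
\end{lemma}

\begin{proof}
Put $W_j=\dd_k\cap\g^j$. We claim that whenever $w_i\in W_j$ and $\sum_i|w_i|_m\lesssim1$, we can write
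\begin{equation}\label{claim}
\sum_i\Ad_{g_i}w_i=r+\sum_i\Ad_{g_i}c_i ,
\end{equation}
where $r\in W_j$ is bounded, $c_i\in\Lambda\cap W_j$, $|c_i|_m\lesssim1$, and only $O(1)$ of the $c_i$ are nonzero. This is trivial for $j=s+1$, and we use descending induction on $j$.

Let $M=\sum_i|w_i|_m$, which we may assume positive. The left side of \eqref{claim} is a convex combination of the vectors $\Ad_{g_i}(Mw_i/|w_i|_m)$ with $w_i\ne0$. By Carath\'eodory's theorem, it equals $\sum_{i\in I}\Ad_{g_i}w_i'$, where $|I|\le\dim\g+1$, $w_i'\in W_j$ and $|w_i'|_m\le M$.

Write $w_i'=\lambda_i+r_i$ with $\lambda_i\in\Lambda\cap W_j$ and $r_i$ bounded. Then $|r_i|_m\lesssim1/m$ and $|\lambda_i|_m\lesssim1$. Telescoping gives
\[
\Ad_{g_i}r_i=r_i+\sum_{l<i}\Ad_{g_l}(\Ad_{u_l}-1)r_i .
\]
The vectors $(\Ad_{u_l}-1)r_i$ lie in $W_{j+1}$. By \eqref{ad}, the sum of their $|\cdot|_m$ norms over $i\in I$ and $l<i$ is $O(K/m)=O(1)$. Apply the induction hypothesis to them, add the $\lambda_i$ to the resulting $c_i$, and add the $r_i$ to the resulting $r$. This proves the claim.

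Now take $j=1$ and $w_i=z_i$. By \eqref{claim}, $r$ is congruent modulo $\dd_{k+1}$ to an element of $\Gamma\cap\dd_k$. Since $r$ is bounded and $\Gamma\cap\dd_{k+1}$ is cocompact in $\dd_{k+1}$, we can choose this element $\gamma$ to be bounded. As $g_0$ is the identity, it remains to replace $c_0$ by $\gamma c_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
The case $k=1$ is Lemma \ref{first}. Assume the theorem for some $k<\ell$, put $m=K^{k+\sigma}$, and let $d_1(g)\lesssim Km$. Factor $g$ as in \eqref{split} for $d_1$, so that $d_1(u_i)\lesssim m$. The induction hypothesis gives $u_i=z_ih_i$ with
\[
z_i\in\Gamma\cap\dd_k,\qquad|z_i|_m\lesssim1/K,\qquad d_2(h_i)\le d_1(u_i)+Cm/K .
\]
Take the $c_i$ from Lemma \ref{concentrate} and set $h=c_0h_0c_1h_1\cdots c_{K-1}h_{K-1}$. By \eqref{transport},
\[
hg^{-1}=\prod_i\Ad_{g_i}(c_iz_i^{-1}),
\]
and this lies in $\dd_{k+1}$ by the choice of the $c_i$. We have $|g_i|_{Km}\lesssim1$ and $|x|_{Km}\le|x|_m/K$ for every $x$. Hence \eqref{ad} and \eqref{prod} give
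\[
|gh^{-1}|_{Km}\lesssim K^{-1}\sum_i\big(|c_i|_m+|z_i|_m\big)\lesssim1/K .
\]
Finally, $\sum_id_2(c_i)\lesssim m$ by \eqref{box}. Since $K\le m$, we get $d_2(h)\le d_1(g)+Cm$. This is the theorem for $k+1$.
\end{proof}

\section{Convergence to the asymptotic cone}\label{upper}

\begin{proof}[Proof of Theorem \ref{compare}(i) and (ii)]
Apply Theorem \ref{approx} with $k=\ell$ and $K=\lceil(2+d_1(g))^{1/(\ell+\sigma)}\rceil$. Since $\dd_\ell=0$, we have $h=g$. Therefore
\[
d_2(g)\le d_1(g)+C(1+d_1(g))^{1-1/(\ell+\sigma)} .
\]
Exchanging the two metrics, which are comparable by \eqref{box}, gives the other inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GH}(i)]
Put $\alpha=1/\ell$ if $\Gamma$ is of Carnot type and $\alpha=1/s$ otherwise. We claim that
\begin{equation}\label{graded}
|d_0(g,h)-d_\infty(g,h)|\lesssim n^{1-\alpha}\qquad\text{whenever }|g|_n+|h|_n\lesssim1 .
\end{equation}
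In the Carnot case the left side vanishes. Otherwise, take the control of a geodesic from $g$ to $h$ in one of the two groups and develop it from $g$ in the other. By Lemma \ref{stability} and \eqref{diff}, the new endpoint differs from $h$ by right multiplication by some $y$ with $|y_j|\lesssim n^{j-1}\le n^{j(1-1/s)}$. Now \eqref{box} gives \eqref{graded}.

The metric $d_0$ is standard, with the same shape as $d_S$, and $\ell\le s$. Theorem \ref{compare}(i) and \eqref{graded} give $|d_S-d_\infty|\lesssim n^{1-\alpha}$ on pairs of lattice points of length $O(n)$. Every point of $G$ is at bounded $d_0$-distance from $\Gamma$, and $d_\infty$ is geodesic. Hence $S^n$ and the $d_\infty$-ball of radius $n$ are at Hausdorff distance $O(n^{1-\alpha})$ for $d_\infty$. Rescaling by $\delta_{1/n}$ finishes the proof.
\end{proof}

\section{Optimality of the exponents}\label{lower}

\subsection{The nilpotency class}

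We first find open sets on which the distance is linear. They will force an approximate isometry to respect the abelianisation very accurately.

\begin{lemma}\label{flat}
Suppose that $\ell=2$ and $S=\{e_1^{\pm1},\dots,e_q^{\pm1}\}$, where the $e_i$ form a basis of $V_1$. Let $\lambda$ be a linear form that factors through $\pi$, with every $\lambda(e_i)=\pm1$. Then each neighbourhood of the origin contains a nonempty open set $\mathcal O$ such that $d_\infty(y)=\lambda(y)$ for $y\in\mathcal O$, and $d_S(g)=\lambda(g)+O(\sqrt n)$ for $g\in\Gamma\cap\delta_n\mathcal O$.
\end{lemma}

\begin{proof}
We may assume that $\lambda(e_i)=1$ for all $i$. The lengths $d_S$, $d_0$ and $d_\infty$ are all at least $\lambda$. Since the $e_i$ generate the Lie algebra of $G_\infty$, some map $E(t)=(t_1e_{i_1})*\dots*(t_Ne_{i_N})$ is a submersion somewhere. Being polynomial, it is a submersion at a point $t^0$ with arbitrarily small positive coordinates.

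The polynomial maps $E_n(t)=\delta_{1/n}\big((nt_1e_{i_1})\cdots(nt_Ne_{i_N})\big)$, formed in $G$, converge coefficientwise to $E$. By the inverse function theorem, a fixed bounded neighbourhood $\mathcal O$ of $E(t^0)$ lies in the image of $(0,\infty)^N$ under $E$, and under $E_n$ for all large $n$. So $d_\infty=\lambda$ on $\mathcal O$ and $d_0=\lambda$ on $\delta_n\mathcal O$. Now apply Theorem \ref{compare}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{GH}(ii)]
For $p\ge2$, let $L_p=\big(\Z[X]/(X^p)\big)\rtimes\langle a\rangle$, where $a$ acts as multiplication by $1+X$. It is generated by $a$ and the constant polynomial $b=1$. It is of Carnot type, with $V_1=\R a\oplus\R b$ and $V_j=\R\ad_a^{j-1}b$ for $2\le j\le p$. Its centre is generated by $X^{p-1}\in V_p$.

Let $\Gamma$ be the quotient of $L_{s-1}\times L_s$ that identifies the generators of the two centres, and call their common image $z$. This group is torsion-free, of class $s$ and derived length two. Let $S$ consist of the four given generators and their inverses. We take $V_j$ to be the sum of the $j$th layers of the two factors for $j\le s-2$, and the $j$th layer of $L_s$ for $j=s-1,s$.

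In the first factor, $z$ is a bracket of length $s-1$, but it lies in $V_s$. That bracket therefore vanishes in $G_\infty$. It follows that $G_\infty=G'\times G''$ is a \emph{direct} product, where $G'$ and $G''$ are the Lie groups of $L_{s-1}/\langle z\rangle$ and $L_s$. The shape is an $\ell^1$ ball, so $d_\infty=d'+d''$, where $d'$ and $d''$ are the distances between the components in $G'$ and in $G''$.

Suppose that $d_{GH}(\mathcal B_n,\mathcal B_\infty)=o(\eta)$ along a subsequence, where $\eta=n^{-1/s}$. Then there are maps $\Phi_n:S^n\to\mathcal B_\infty$ with
\begin{equation}\label{distortion}
d_\infty(\Phi_ng,\Phi_nh)=d_S(g,h)/n+o(\eta),
\end{equation}
uniformly in $g,h$. By Section \ref{upper}, we can choose $\Psi_n:\mathcal B_\infty\to S^n$ such that $\delta_{1/n}\Psi_n$ tends uniformly to the identity. A subsequence of $\Phi_n\Psi_n$ converges uniformly to a distance-preserving map of the compact space $\mathcal B_\infty$ into itself. Such a map is bijective. After composing $\Phi_n$ with its inverse, we may assume that $d_\infty(\Phi_ng,\delta_{1/n}g)\to0$ uniformly on $S^n$.

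Take $\lambda$ and a small $\mathcal O$ as in Lemma \ref{flat}, and choose $p_n\in S^n$ such that $\delta_{1/n}p_n$ converges to a point of $\mathcal O$. There is $r\in(0,1)$ such that, for large $n$ and all $g$ with $d_S(g)\le rn$, both $\delta_{1/n}(g^{-1}p_n)$ and $(\Phi_ng)^{-1}*\Phi_np_n$ lie in $\mathcal O$. Since $s\ge3$, we have $n^{-1/2}=o(\eta)$. So \eqref{distortion} gives
\[
\lambda(\Phi_np_n)-\lambda(\Phi_ng)=\big(\lambda(p_n)-\lambda(g)\big)/n+o(\eta).
\]
The sixteen choices of $\lambda$ span the dual of $V_1$. Taking the smallest $r$, we conclude that
\begin{equation}\label{abelian}
\pi\Phi_ng-\pi\Phi_nh=(\pi g-\pi h)/n+o(\eta)\qquad\text{if }d_S(g),d_S(h)\le rn .
\end{equation}

Let $k=\lfloor cn^{s-1}\rfloor$ with $c>0$ small. Apply Lemma \ref{flat} to the group $L_{s-1}$, with its own dilations. We can choose $u\in L_{s-1}$ such that both $u$ and $z^ku$ lie in the dilated open set, and $d_S(u)\le rn$. Then, for $g\in\{z^0,z^{-k}\}$,
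\[
d_S(g,u)\le\|\pi u\|_{\ell^1}+O(\sqrt n).
\]
On the other hand, $\pi u$ belongs to the first factor, so \eqref{abelian} gives $d'(\Phi_ng,\Phi_nu)\ge\|\pi u\|_{\ell^1}/n-o(\eta)$. Comparison with \eqref{distortion} shows that $d''(\Phi_ng,\Phi_nu)=o(\eta)$ for both choices of $g$. Hence $d''(\Phi_nz^0,\Phi_nz^{-k})=o(\eta)$.

The same argument applies to $L_s$, because $k=o(n^s)$. It gives $d'(\Phi_nz^0,\Phi_nz^{-k})=o(\eta)$. By \eqref{distortion}, $d_S(z^k)=o(n^{1-1/s})$. But $d_S(z^k)\gtrsim k^{1/s}$ by \eqref{box}, which is a contradiction.
\end{proof}

\subsection{The derived length}

We build a system that forces a correction at each of the scales used in Theorem \ref{approx}. Fix $\ell\ge3$ and put $p=\ell-2$. It is enough to treat $0<\eps<\ell^{-2}$.

We introduce real coordinates with integer weights, arranged in blocks, and define a vector field $T$ by its action on them. A \emph{chain} over a coordinate $y$ of weight $w$ consists of $m=\lfloor w/\eps\rfloor+1$ new coordinates $x_1,\dots,x_m$, of weights $w+1,\dots,w+m$, with $Tx_1=y$ and $Tx_{i+1}=x_i$.
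\begin{itemize}
\item Block $0$ is a single coordinate $a$ of weight one, with $Ta=0$.
\item Block $1$ consists of a coordinate $z_0$ of weight two with $Tz_0=\kappa$, a chain over $a$ and a chain over $z_0$. The positive integer $\kappa$ is chosen below.
\item For $1\le j\le p$, let $q_j$ be twice the product of all weights in blocks $0,\dots,j$. Put $\rho_j=(\sum_yy^{q_j/w(y)})^{1/q_j}$, where $y$ runs over the coordinates in those blocks and $w(y)$ is its weight. Block $j+1$ consists of a coordinate $z_j$ of weight $q_j+1$ with $Tz_j=\rho_j^{q_j}$, and a chain over $z_j$.
\end{itemize}
Let $A=\partial_a$ and $B=a\,\partial_{z_0}$. Let $s$ be the largest weight, which does not depend on $\kappa$.

\begin{lemma}\label{algebra}
The Lie algebra $\mathfrak h$ generated by $A,B,T$ has class at most $s$ and derived length at most $\ell$.
\end{lemma}

\begin{proof}
Each generator lowers the weighted degree of polynomials, which gives the first assertion. Let $\mathfrak n_k$ consist of the polynomial fields whose components in block $j$ depend only on earlier blocks, and vanish for $j<k$. Then $[\mathfrak n_k,\mathfrak n_k]\subset\mathfrak n_{k+1}$ and $\mathfrak n_{p+2}=0$. We have $B\in\mathfrak n_1$ and $T\in T_0+\mathfrak n_1$, where $T_0$ is linear, block diagonal and zero on block $0$. The fields $A$ and $T_0$ commute and normalise $\mathfrak n_1$. Hence $[\mathfrak h,\mathfrak h]\subset\mathfrak n_1$, and the $k$th derived algebra lies in $\mathfrak n_k$.
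\end{proof}

Let $\g$ be the free Lie algebra of class $s$ and derived length at most $\ell$ on three generators, again written $A,B,T$. It is graded and defined over $\mathbb Q$. So $S=\{A,B,T\}^{\pm1}$ generates a lattice $\Gamma$ of Carnot type.

Put $T'=T-\kappa[A,B]$. The group element $T^{-1}T'$ is a polynomial in $\kappa$ with coefficients in $\mathbb Q\Lambda$ and no constant term. We can therefore choose $\kappa$ so that $T'\in\Gamma$. Let $S'=S\cup\{T'\}^{\pm1}$ and $g_n=(T')^n$. The sets $S$ and $S'$ have the same shape, $d_{S'}(g_n)=n$, and $d_S\ge d_\infty$.

The vector fields above are triangular, hence complete. By Lemma \ref{algebra} they define a right action of $G$. The field $T'=T-\kappa\,\partial_{z_0}$ vanishes at the origin, so $g_n$ fixes the origin.

Let $L=d_\infty(g_n)\ge n$, and let $(u_A,u_B,u_T)$ be the control of a geodesic to $g_n$, with $|u_A|+|u_B|+|u_T|=1$. The trajectory of $u_AA+u_BB+u_TT$ that starts at the origin returns there at time $L$. From now on the coordinates are evaluated along this trajectory. Define the \emph{cost} of an interval $J\subset[0,L]$ to be $\int_J(1-u_T)$. It dominates $\int_J(|u_A|+|u_B|)$, and the cost of $[0,L]$ is $L-n$.

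Wherever $\rho_j\ge1$, each coordinate $y$ in blocks $0,\dots,j$ satisfies $|\dot y|\lesssim\rho_j^{w(y)-1}$. Consequently,
\begin{equation}\label{lip}
|\dot\rho_j|\lesssim1\qquad\text{wherever }\rho_j\ge1 .
\end{equation}
In particular, all coordinates are bounded by a fixed power of $L$ when $L$ is large.

\begin{lemma}\label{monotone}
There is a constant $M$ with the following property. Let $1\le j\le p$ and $\Delta\ge1$. Suppose that $J$ has cost at most $\Delta$, that $|J|\ge M\Delta$, and that $\max_J\rho_j\ge M\Delta$. Then the increment of $z_j$ over $J$ lies between $\frac12\int_J\rho_j^{q_j}$ and $\int_J\rho_j^{q_j}$.
\end{lemma}

\begin{proof}
Put $\bar\rho=\max_J\rho_j$ and take $M\ge2$. By \eqref{lip}, $\rho_j\ge\bar\rho/2$ on a subinterval of length $\gtrsim M\Delta$. So $\int_J\rho_j^{q_j}\gtrsim M\Delta\bar\rho^{\,q_j}$, with a constant independent of $M$. The increment of $z_j$ falls short of this integral by $\int_J(1-u_T)\rho_j^{q_j}$, which lies in $[0,\Delta\bar\rho^{\,q_j}]$. Now take $M$ large.
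\end{proof}

Call a coordinate $y$ \emph{steady} on $J$ if $Z\le|y|\le4Z$ on $J$ for some $Z\ge1$.

\begin{lemma}\label{chain}
Let $x_1,\dots,x_m$ be a chain over $y$. If $y$ is steady on $J$ and the cost of $J$ is at most a sufficiently small multiple of $|J|$, then $\max_J|x_m|\gtrsim|J|^m$.
\end{lemma}

\begin{proof}
Suppose that $Z\le|y|\le4Z$ on $J$, so that $y$ has constant sign. Since $\dot x_1=yu_T$, the increment of $x_1$ over $J$ has modulus at least $Z|J|/2$. At one endpoint we thus have $|x_1|=2Z'$ with $Z'\ge Z|J|/8$. As $|\dot x_1|\le4Z$, we get $Z'\le|x_1|\le4Z'$ on the adjacent subinterval of length $|J|/32$. Repeat the argument for $x_2,\dots,x_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}(iii)]
Put $\theta=L^{-1/\ell-\eps}$ and $L_j=L^{(j+2)/\ell}$ for $0\le j\le p$. Suppose that $L-n\le\theta L$ for arbitrarily large $n$. We construct, for $j=p,\dots,1$, an interval $I_j$ such that
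\begin{equation}\label{descent}
|I_j|=L_j,\qquad\text{cost}(I_j)\lesssim\theta L_j,\qquad\max_{I_j}\rho_j\lesssim\theta L_j .
\end{equation}
For $j=p$ take $I_p=[0,L]$. The last bound follows from Lemma \ref{monotone} with $\Delta=\theta L$, because $z_p(0)=z_p(L)$.

Suppose that $I_j$ has been found. By averaging, it contains an interval $I$ of length $3L_{j-1}$ and cost at most $\Delta=C\theta L_{j-1}$. Note that $\Delta\to\infty$ and $\Delta=o(L_{j-1}/\log L)$. Let $y$ be a coordinate whose chain lies in block $j$. For each fixed $c>0$ and all large $L$, we claim that
\begin{equation}\label{unsteady}
\text{$y$ is not steady on any $J\subset I$ with }|J|\ge cL_{j-1}/\log L .
\end{equation}
Otherwise, writing $w$ for the weight of $y$, Lemma \ref{chain} and \eqref{descent} would give
\[
(L_{j-1}/\log L)^m\lesssim\max_J|x_m|\lesssim(\theta L_j)^{m+w}\le(L_{j-1}L^{-\eps})^mL^w .
\]
This is impossible, since $m\eps>w$.

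\emph{The case $j\ge2$.} Let $I_{j-1}$ be the middle third of $I$. We show that $\rho_{j-1}<M\Delta$ there, which gives \eqref{descent} for $j-1$. Suppose instead that $\rho_{j-1}(t_0)\ge M\Delta$ at some $t_0\in I_{j-1}$. If $z_{j-1}(t_0)\ge0$, put
\[
F(t)=z_{j-1}(t_0)+\int_{t_0}^t\rho_{j-1}^{q_{j-1}} .
\]
On $[t_0+M\Delta,t_0+L_{j-1}]$, Lemma \ref{monotone} gives $F/2\le z_{j-1}\le F$. On this interval $F$ is nondecreasing, and $2\le F\le L^C$ by \eqref{lip}. So the interval splits into $O(\log L)$ pieces, on each of which $F$ varies by a factor of at most two. The coordinate $z_{j-1}$ is steady on the longest piece, contrary to \eqref{unsteady}. If $z_{j-1}(t_0)<0$, apply the same argument to $-z_{j-1}$ on the left of $t_0$.

\emph{The case $j=1$.} Now \eqref{unsteady} applies to both $a$ and $z_0$. The oscillation of $a$ on $I$ is at most $\Delta$. Since $a$ is not steady on $I$, it follows that $|a|\le2\Delta$ there. From $\dot z_0=au_B+\kappa u_T$ we obtain
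\[
z_0(t)-z_0(t')=\kappa(t-t')+O(\Delta^2),\qquad t,t'\in I .
\]
Here $\Delta^2\lesssim L_0L^{-2\eps}=o(L_0)$. Hence $|z_0|\ge\kappa L_0$ at one endpoint of $I$, and $z_0$ is steady on the adjacent subinterval of length $L_0/4$. This contradicts \eqref{unsteady}.

We conclude that $L-n>\theta L\ge n^{1-1/\ell-\eps}$ for all large $n$. Since $\eps<\ell^{-2}$, part (i) shows that the derived length of $\Gamma$ cannot be smaller than $\ell$.
\end{proof}

\end{document}
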